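\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\hypersetup{pdfborder = {0 0 0}}
\newtheorem{THM}{Theorem}
\newtheorem{Lemma}[THM]{Lemma}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SI}{\mathbb{S}_{\infty}}
\newcommand{\dm}{\partial_{\min}G}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Geometric and Martin boundaries of a plane map]{Geometric and Martin boundaries of a plane map with unbounded degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Angel, Hutchcroft, Nachmias, and Ray that the unit circle is the Martin boundary of a hyperbolic unimodular random triangulation circle packed in the disk. More generally, the Martin boundary of any unimodular random plane map with finite faces and $\E[\deg\log\deg]<\infty$ is a circle as soon as the map carries a non-constant bounded harmonic function. We assume no bound on the degrees, which is the discrete form of a lower curvature bound. The proof rests on a deterministic substitute for uniformization: if the harmonic measure of a plane map has no atoms, then its Martin boundary maps continuously onto a circle, and this map is one-to-one except over a countable set. This applies to every triangulation with all degrees at least seven, and we show by example that for such a triangulation the exceptional set can be non-empty.
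\end{abstract}

\maketitle

\section{Introduction}

A negatively curved space has one boundary at infinity built from its geodesics and another built from its positive harmonic functions, and deciding when the two agree is a classical problem. The standard comparisons depend on a uniform Harnack inequality, and thus on a lower curvature bound. In dimension two, one may hope that planarity makes such a bound unnecessary. We study this question for surfaces glued together from polygons. If the polygons are equilateral triangles, the curvature at a vertex $x$ is $(6-\deg x)\pi/3$, so a lower curvature bound is an upper bound on the degrees. The most studied random surfaces satisfy no such bound.

\subsection{Basic definitions}
By a \emph{plane map} we mean an infinite, connected, locally finite graph $G$, with loops and multiple edges allowed, drawn in the plane so that every compact set meets finitely many edges and every face is bounded. Maps are considered up to homeomorphism of the plane. We write $V$ for the vertex set, $o$ for a base vertex, and $X_n$ for simple random walk, whose law from $x$ is $\Prob_x$. The map is \emph{Liouville} if all of its bounded harmonic functions are constant.

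If $G$ is transient, its (symmetric) Green's function and its Martin kernel are
\[
g(x,y)=\frac{1}{\deg y}\sum_{n\geq0}\Prob_x(X_n=y)\quad\text{and}\quad K(x,y)=\frac{g(x,y)}{g(o,y)} .
\]
The Martin compactification $V\cup\partial G$ is the smallest compactification of $V$ to which every $K(x,\cdot)$ extends continuously. Each point $\alpha$ of the Martin boundary $\partial G$ gives a positive harmonic function $K_\alpha=K(\cdot,\alpha)$. We let $\dm$ be the set of $\alpha$ for which $K_\alpha$ is minimal, that is, dominates no positive harmonic functions other than its own multiples. The walk converges almost surely to a point $X_\infty\in\dm$, and the law $\nu$ of $X_\infty$ under $\Prob_o$ is the \emph{harmonic measure}.

A geometric boundary comes from drawing $G$ in the open unit disk $D$. We call such a drawing \emph{faithful} if the Euclidean diameters of the edges tend to zero and the walk converges almost surely to a point of $\partial D$, the law of which has full support and no atoms. We say that $\partial G$ and $\partial D$ are \emph{naturally homeomorphic} if the identity map of $V$ extends to a homeomorphism from $V\cup\partial G$ to $V\cup\partial D$.

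Finally, a random rooted map $(G,o)$ is \emph{unimodular} if it obeys the mass transport principle
\[
\E\sum_{y\in V}T(G,o,y)=\E\sum_{x\in V}T(G,x,o)
\]
for every non-negative measurable function $T$ of a map with two marked vertices. Informally, $o$ is a uniformly chosen vertex. Local limits of finite maps with a uniformly chosen root are unimodular; see \cite{AL}.

\subsection{Previous work for smooth surfaces}
Anderson and Schoen \cite{AS} identified the Martin boundary of a Cartan-Hadamard manifold with its sphere at infinity under pinched negative curvature (see also \cite{Ancona87}). In dimension three and higher, the upper bound alone does not even give solvability of the Dirichlet problem at infinity \cite{Ancona94}. On surfaces it does, by \cite{HK} and \cite{Neel14}.

Our starting point is the work of Neel \cite{Neel19}. By uniformization, the Martin boundary of a transient Cartan-Hadamard surface is a circle. Neel showed that when the Dirichlet problem at infinity is solvable, this circle maps continuously onto the geometric boundary, and that the map is a homeomorphism exactly when the exit distribution of Brownian motion has no atoms. He verified this condition under matched upper and lower curvature bounds, and raised the question of whether the lower bounds are needed. We treat the discrete form of this question, not the smooth one. The basic difference is that random walk on a graph has no conformal invariance, so that even the topology of the Martin boundary is unknown at the outset.

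\subsection{Previous work for plane maps}
For graphs of bounded degree, the picture is well understood. Ancona \cite{Ancona88} identified the Martin boundary of a non-amenable Gromov hyperbolic graph with its Gromov boundary. Benjamini and Schramm \cite{BS} showed that the walk on a triangulation circle packed in $D$ converges to $\partial D$, and Angel, Barlow, Gurel-Gurevich, and Nachmias \cite{ABGN} proved that $\partial D$ is then the Martin boundary. For square tilings and a unified treatment, see \cite{Geo} and \cite{HP}. The results of \cite{HP} on bounded harmonic functions allow unbounded degrees, but those on the Martin boundary do not.

Angel, Hutchcroft, Nachmias, and Ray \cite{AHNR} replaced bounded degree by unimodularity. Their setting is a simple, one-ended, unimodular random triangulation of the plane which is \emph{CP hyperbolic}, meaning that it has a circle packing with carrier $D$. For ergodic triangulations, this is equivalent to $\E[\deg o]>6$, that is, to negative mean curvature. Assuming $\E[(\deg o)^2]<\infty$, they proved that the drawing given by the centers of the circles is almost surely faithful, and that every bounded harmonic function is the Poisson integral of a function on $\partial D$. Among the open problems that close their paper is the conjecture that $\partial D$ is also the Martin boundary. The gap between the two statements is that the first concerns almost every boundary point and the second concerns every boundary point, including those reached through vertices of ever larger degree.

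\subsection{Summary of results}
Our main result, proven in Section \ref{Sect:Id}, determines the Martin boundary for a considerably larger class of maps.

\begin{THM}\label{THM:Main}
Let $(G,o)$ be a unimodular random plane map with
\[
\E\left[\deg o\,\log\deg o\right]<\infty .
\]
Almost surely, if $G$ is not Liouville, then $\partial G$ is homeomorphic to a circle and all of its points are minimal. In this case, $\partial G$ is naturally homeomorphic to $\partial D$ for every faithful drawing of $G$.
\end{THM}

By \cite{AHNR2}, an ergodic map of this kind fails to be Liouville exactly when its mean curvature is negative. Examples include the Poisson-Delaunay triangulation of the hyperbolic plane \cite{BPP} and (after the usual reweighting by the degree of the root) the planar stochastic hyperbolic triangulations of \cite{Curien}. The conjecture of \cite{AHNR} is a special case.

\begin{THM}\label{THM:CP}
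Let $(G,o)$ be a simple, one-ended, CP hyperbolic unimodular random triangulation of the plane with $\E[(\deg o)^2]<\infty$, circle packed in $D$. Then almost surely $\partial G$ is naturally homeomorphic to $\partial D$. Further, for every $\xi\in\partial D$, the kernel $K_\xi$ is, up to a constant factor, the only positive harmonic function that is bounded outside each neighborhood of $\xi$ and tends to zero along almost every path of the walk.
\end{THM}

In place of uniformization, we use the following deterministic result, proven in Section \ref{Sect:Planar}. It makes no assumption on the degrees.

\begin{THM}\label{THM:Det}
Let $G$ be a transient plane map whose harmonic measure has no atoms. Then there is a continuous surjection $\theta:\partial G\to\bR/\bZ$, taking $\nu$ to Lebesgue measure, such that for any adjacent vertices $x$ and $x'$,
\begin{equation}\label{Eqn:Osc}
\sum_{\xi\in\bR/\bZ}\ \osc_{\alpha\in\theta^{-1}(\xi)}\ \log\frac{K_\alpha(x)}{K_\alpha(x')}\leq 3\log\left(\deg x\,\deg x'\right).
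\end{equation}
In particular, all but countably many fibers of $\theta$ are single points.

Any plane map with a faithful drawing satisfies the hypothesis. For such a drawing, the identity map of $V$ extends to a continuous map from $V\cup\partial G$ onto $V\cup\partial D$, which on $\partial G$ is $\theta$ followed by a homeomorphism.
\end{THM}

We call $\xi$ \emph{exceptional} if $\theta^{-1}(\xi)$ has more than one point. In contrast to the smooth case, the absence of atoms does not rule out exceptional points, and neither does a negative upper curvature bound. To state this, let $G$ be a simple plane triangulation with all degrees at least seven. Making each face a hyperbolic triangle with angles $2\pi/7$ produces a $\mathrm{CAT}(-1)$ surface $M$, with circle at infinity $\SI(M)$.

\begin{THM}\label{THM:Seven}
For any such triangulation, the Dirichlet problem at infinity is solvable, and the identity map of $V$ extends to a continuous surjection of $\partial G$ onto $\SI(M)$ which is one-to-one except over a countable set. There is such a triangulation for which this surjection is not one-to-one.
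\end{THM}

Thus for triangulated surfaces, the lower curvature bound cannot simply be dropped, but it can be replaced by unimodularity and a moment condition.

The idea behind Theorem \ref{THM:Main} is as follows. Over an exceptional point there are two distinguished minimal harmonic functions, and we consider the level curves of their ratio. By \eqref{Eqn:Osc}, the family of all such curves crosses an edge with finite mean intensity, so mass transport forbids a typical curve from having a distinguished edge. On the other hand, one end of each curve is trapped in a region of harmonic measure zero, and this does distinguish an edge.

Some of the ingredients have a history. Paths in the plane are used as barriers in \cite{Neel14} and \cite{HP}, among other places. The sign alternation argument behind \eqref{Eqn:Osc} is a form of the total positivity of circular planar networks \cite{CIM}. Treating logarithmic cross-ratios as a measure on curves is in the spirit of geodesic currents \cite{Bonahon}.

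\section{Background results}

For a positive harmonic function $h$, the $h$-process is the Markov chain obtained by multiplying the transition probability from $x$ to $y$ by $h(y)/h(x)$. We denote its law by $\Prob^h_x$. A potential is a finite function of the form $\sum_y c_y\,g(\cdot,y)$ with $c_y\geq0$. We use the following standard facts; see \cite{Dynkin} or Chapter 7 of \cite{Woess}.

\begin{THM}\label{THM:Martin}
Let $G$ be transient and let $h$ be a positive harmonic function.
\begin{enumerate}
\item There is a unique finite measure $\nu_h$ on $\dm$ with $h=\int K_\alpha\,\nu_h(d\alpha)$.
\item Under $\Prob^h_x$, $X_n$ converges almost surely to a point $X_\infty\in\dm$ with law $h(x)^{-1}K_\alpha(x)\,\nu_h(d\alpha)$, and every shift-invariant event is almost surely determined by $X_\infty$. If $h$ is minimal, such an event has probability zero for all $x$ or probability one for all $x$.
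\item If $f$ is the sum of a potential and a non-negative harmonic function $k$, then $\Prob^h_x$-almost surely,
\[
\frac{f(X_n)}{h(X_n)}\longrightarrow\frac{d\nu_k}{d\nu_h}(X_\infty),
\]
where the derivative is that of the absolutely continuous part of $\nu_k$.
\end{enumerate}
\end{THM}

Note that $\nu=\nu_1$. When $h=K_\alpha$, we write $\nu_\alpha$ for $\nu_h$ and speak of the $\alpha$-process. We also have the trivial Harnack inequality: if $f\geq0$ is superharmonic and $x$ and $x'$ are adjacent, then
\begin{equation}\label{Eqn:Harnack}
f(x')\leq f(x)\deg x .
\end{equation}

A \emph{ray} is a simple infinite path in $G$, and a \emph{line} is a simple doubly infinite path. A line divides the plane into two open \emph{sides}, and a path in $G$ from one side to the other must visit a vertex of the line. Finitely many rays that are eventually pairwise disjoint have a cyclic order, which depends only on their tails. If a line is made from tails of two such rays, then the cyclic order determines, and is determined by, the side that eventually contains a third.

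An infinite path converging to a boundary point contains a ray converging to the same point, obtained by erasing loops. In particular, every $\beta\in\dm$ is the limit of a ray. Rays converging to distinct points $\beta,\beta'\in\dm$ are eventually disjoint, so tails of them can be joined to form a line, which we call a line from $\beta$ to $\beta'$. If both rays lie in a connected subgraph, the line can be chosen in that subgraph.

Finally, let $(G,o)$ be unimodular with $\E[\deg o]<\infty$. Bias its law by $\deg o$, and let $(X_n)_{n\geq0}$ and $(X_{-n})_{n\geq0}$ be independent walks from $o$. The resulting law $\Q$ of $(G,(X_n)_{n\in\bZ})$ is invariant under the shift of time \cite[Section 4]{AL}. The next lemma is a standard consequence; compare \cite{AHNR}.

\begin{Lemma}\label{Lem:Atoms}
Let $(G,o)$ be unimodular with $\E[\deg o]<\infty$. Almost surely, if $G$ is not Liouville, then $G$ is transient and $\nu$ has no atoms.
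\end{Lemma}

\begin{proof}
Recurrent maps are Liouville, so we may assume $G$ is transient. Let $a(x)$ be the largest mass that the law of $X_\infty$ under $\Prob_x$ gives to a point. If the walk converges to an atom, then $a(X_n)\to1$ by L\'evy's zero-one law. The sequence $a(X_n)$ is stationary under $\Q$, so Poincar\'e recurrence gives $a(X_0)\geq\liminf a(X_n)$ almost surely. Hence if there is an atom, then $a(o)=1$ and $G$ is Liouville.
\end{proof}

\section{Planarity and the Martin boundary}\label{Sect:Planar}

Throughout this section, $G$ is a fixed transient plane map.

\subsection{Lines as barriers}
The following lemma does the work that a boundary Harnack principle usually does.

\begin{Lemma}\label{Lem:Barrier}
Let $\Gamma$ be a line from $\beta$ to $\beta'$, let $W$ be one of its sides, and suppose that $\alpha\in\partial G$ is a limit of vertices outside $W$. Then almost surely, the $\alpha$-process either converges to $\beta$ or $\beta'$, or visits $W$ only finitely often.
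\end{Lemma}

\begin{proof}
Let $y_n\to\alpha$ with $y_n\notin W$, and let $H(y,z)$ be the probability that the walk from $y$ first meets $\Gamma$ at $z$. For $x\in W$, we have $g(y_n,x)=\sum_{z}H(y_n,z)g(z,x)$. By the symmetry of $g$, this says that
\[
K(x,y_n)=\sum_{z\in\Gamma}\mu_n(z)K(x,z),\quad\text{where}\quad \mu_n(z)=\frac{H(y_n,z)\,g(z,o)}{g(y_n,o)} .
\]
Since $g(\cdot,o)$ is superharmonic, $\mu_n$ has mass at most one. The vertices of $\Gamma$, together with $\beta$ and $\beta'$, form a compact subset of the Martin compactification, so a subsequence of the $\mu_n$ converges weakly to a measure $\mu$ on this set. Then $f=\int K(\cdot,z)\,\mu(dz)$ agrees with $K_\alpha$ on $W$. But $f$ is the sum of a potential and a linear combination of $K_\beta$ and $K_{\beta'}$. By Theorem \ref{THM:Martin}(3), $f/K_\alpha$ tends to zero along the $\alpha$-process, almost surely on the event that its limit is neither $\beta$ nor $\beta'$. Since $f/K_\alpha=1$ on $W$, the lemma follows.
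\end{proof}

\begin{Lemma}\label{Lem:Order}
There is a cyclic order on $\dm$ with the following properties.
\begin{enumerate}
\item Rays converging to distinct points of $\dm$ have the same cyclic order as their limits.
\item Let $\Gamma$ be a line from $\beta$ to $\beta'$. The intervals $(\beta,\beta')$ and $(\beta',\beta)$ are open in $\dm$. Each of them is \emph{faced} by one side $W$ of $\Gamma$, in the sense that all vertices close enough to any given point of the interval lie in $W$, and the two intervals are faced by different sides.
\item If $\alpha\in\partial G$ is a limit of vertices outside a side $W$ of $\Gamma$, then $\nu_\alpha$ gives no mass to the interval faced by $W$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\Gamma$ be a line from $\beta$ to $\beta'$, and let $\alpha$ be a third minimal point. The $\alpha$-process eventually avoids $\Gamma$, so it eventually remains on one side $W$. Since $\alpha$ is minimal, $W$ is not random. By Lemma \ref{Lem:Barrier}, $\alpha$ is not a limit of vertices outside $W$, so every vertex in some neighborhood of $\alpha$ lies in $W$.

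It follows that the cyclic order of three rays converging to $\alpha$, $\beta$, and $\beta'$ does not depend on the choice of the first ray. By symmetry, it does not depend on the choice of the other two either. This defines the order and gives (1) and (2). For (3), note that a path converging to a point of the interval faced by $W$ is eventually in $W$, and apply Lemma \ref{Lem:Barrier} and Theorem \ref{THM:Martin}(2).
\end{proof}

\subsection{The circle}
For the rest of this section, we assume that $\nu$ has no atoms (except that in Section \ref{Sect:Drawings} we verify this). We obtain a circle by collapsing the intervals of harmonic measure zero.

\begin{Lemma}\label{Lem:Circle}
There is a continuous surjection $\theta:\partial G\to\bR/\bZ$, taking $\nu$ to Lebesgue measure, with the following properties.
\begin{enumerate}
\item For distinct $\beta,\beta'\in\dm$, we have $\theta(\beta')-\theta(\beta)=\nu((\beta,\beta'))$ modulo one.
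\item For every $\alpha\in\partial G$, $\nu_\alpha$ is concentrated on the fiber of $\theta$ containing $\alpha$.
\item Let $\Gamma$ be a line from $\beta$ to $\beta'$, where $\theta(\beta)\neq\theta(\beta')$. If $\theta(\alpha)$ lies in the open arc from $\theta(\beta)$ to $\theta(\beta')$, then all vertices close enough to $\alpha$ lie on the side of $\Gamma$ facing $(\beta,\beta')$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix $\beta_0\in\dm$. Set $\theta(\beta_0)=0$, and set $\theta(\beta)=\nu((\beta_0,\beta))$ for the other minimal points. Then (1) holds. For $s\in(0,1)$, let $S$ be the set of minimal $\beta\neq\beta_0$ with $\nu((\beta_0,\beta))\leq s$. Apart from a possible largest element, $S$ is the union of the nested open sets $(\beta_0,\beta)$ with $\beta\in S$. Countably many of these have the same union, since $\dm$ is a separable metric space. So $S$ is Borel and $\nu(S)\leq s$. In the same way, the complement of $S$ has measure at most $1-s$. Thus $\theta$ takes $\nu$ to Lebesgue measure, and in particular $\theta(\dm)$ is dense.

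Now let $\alpha\in\partial G$. Given a line from $\beta$ to $\beta'$, $\alpha$ is a limit of vertices outside at least one of its sides, so $\nu_\alpha$ vanishes on $(\beta,\beta')$ or on $(\beta',\beta)$. If the support of $\theta_*\nu_\alpha$ had two points, we could separate them by $\theta(\beta)$ and $\theta(\beta')$, and both intervals would have positive mass. So $\theta_*\nu_\alpha$ is a point mass, and we define $\theta(\alpha)$ to be its location. This extends the previous definition and gives (2). In the situation of (3), $\nu_\alpha$ is concentrated on $(\beta,\beta')$, so (3) follows from Lemma \ref{Lem:Order}(3).

For continuity, choose $\beta$ and $\beta'$ as in (3), with $\theta(\beta)$ and $\theta(\beta')$ close to $\theta(\alpha)$. Every $\alpha'\in\partial G$ near $\alpha$ is a limit of vertices on the side facing $(\beta,\beta')$. By (3) applied to the other side, $\theta(\alpha')$ lies in the closed arc from $\theta(\beta)$ to $\theta(\beta')$. Finally, the image of $\theta$ is compact and dense, so $\theta$ is onto.
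\end{proof}

A different choice of $\beta_0$ rotates $\theta$. The fibers of $\theta$ do not depend on $o$ either, since harmonic measures from different vertices have the same null sets.

\subsection{Exceptional points}
We next show that every fiber has two distinguished minimal points, and that there are few non-trivial fibers.

\begin{Lemma}\label{Lem:Ends}
For each $\xi\in\bR/\bZ$, there are minimal points $\alpha^+(\xi)$ and $\alpha^-(\xi)$ in $\theta^{-1}(\xi)$ such that $\alpha\to\alpha^{+}(\xi)$ as $\theta(\alpha)\downarrow\xi$ and $\alpha\to\alpha^{-}(\xi)$ as $\theta(\alpha)\uparrow\xi$ (with $\theta(\alpha)\neq\xi$). They are distinct if and only if $\xi$ is exceptional.
\end{Lemma}

\begin{proof}
Let $F$ be the set of minimal points in $\theta^{-1}(\xi)$. Fix a minimal point $\beta'$ with $\theta(\beta')\neq\xi$, and order $F$ linearly by cutting the cyclic order at $\beta'$. Suppose that $\alpha_n\to\alpha$ and $\theta(\alpha_n)\downarrow\xi$. Then $\theta(\alpha)=\xi$, so $\nu_\alpha$ is concentrated on $F$.

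Given $\beta\in F$, take a line from $\beta$ to $\beta'$. By Lemma \ref{Lem:Circle}(3), $\alpha_n$ is a limit of vertices on the side facing $(\beta,\beta')$ for all large $n$, and hence so is $\alpha$. By Lemma \ref{Lem:Order}(3), $\nu_\alpha((\beta',\beta))=0$. The open sets $(\beta',\beta)$ with $\beta\in F$ cover $F$, apart from a possible largest element, and again countably many of them suffice. Therefore $F$ has a largest element $\alpha^+(\xi)$, and $\nu_\alpha$ is the point mass there, which means that $\alpha=\alpha^+(\xi)$. The first limit now follows from compactness. Similarly, the second limit is the smallest element of $F$. If the two agree, then $F$ is a single point, and so is the whole fiber by Lemma \ref{Lem:Circle}(2).
\end{proof}

\begin{Lemma}\label{Lem:Osc}
Inequality \eqref{Eqn:Osc} holds, and there are at most countably many exceptional points.
\end{Lemma}

\begin{proof}
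Fix distinct adjacent vertices $x$ and $x'$ and a real number $s$, and let $u=g(\cdot,x)-e^sg(\cdot,x')$. We first claim that $\{u>0\}$ is connected (or empty). Suppose that $C$ is a component not containing $x$, and let $\tau$ be the exit time from $C$. For $y\in C$,
\[
g(y,x)=\E_y\left[g(X_\tau,x);\tau<\infty\right]\leq e^s\,\E_y\left[g(X_\tau,x');\tau<\infty\right]\leq e^sg(y,x'),
\]
which is absurd. So every component contains $x$. In the same way, $\{u<0\}$ is connected.

Let $R(\alpha)=\log(K_\alpha(x)/K_\alpha(x'))$. If $R(\alpha)>s$, then by Lemma \ref{Lem:Circle}(2) there is a minimal point $\beta$ in the same fiber with $R(\beta)>s$, and a ray converging to $\beta$ is eventually in $\{u>0\}$. The corresponding statement holds if $R(\alpha)<s$. Suppose that there are four fibers on each of which $R-s$ takes both signs. Then we can find minimal points $\beta_1,\beta_2,\beta_3,\beta_4$, in this cyclic order, at which the signs of $R-s$ alternate. By connectedness, there are a line from $\beta_1$ to $\beta_3$ and a line from $\beta_2$ to $\beta_4$ on which $u$ has opposite signs. These lines are disjoint, yet the two ends of the second lie on different sides of the first, a contradiction.

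Thus each $s$ lies strictly between the minimum and maximum of $R$ on at most three fibers. By \eqref{Eqn:Harnack}, $R$ takes values in an interval of length $\log(\deg x\deg x')$, and integrating in $s$ gives \eqref{Eqn:Osc}. If $\xi$ is exceptional, then its term in \eqref{Eqn:Osc} is positive for some edge, so there are only countably many such $\xi$.
\end{proof}

\subsection{Drawings in the disk}\label{Sect:Drawings}
It remains to compare $\theta$ with a given geometric boundary.

\begin{proof}[Proof of Theorem \ref{THM:Det}]
The first part is contained in Lemmas \ref{Lem:Circle} and \ref{Lem:Osc}. Now suppose that $G$ has a faithful drawing. Let $\Xi\in\partial D$ be the limit of the walk and let $\omega$ be its law under $\Prob_o$. Then $G$ is transient, and $\Xi$ is almost surely a function of $X_\infty$ by Theorem \ref{THM:Martin}(2). Since $\omega$ has no atoms, neither does $\nu$.

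Because the diameters of the edges tend to zero, erasing the loops from a path of the walk gives a ray which, as a curve in $D$, converges to $\Xi$. So for independent walks, the limits in $\partial D$ almost surely have the same cyclic order as the limits in $\dm$. It follows from Lemma \ref{Lem:Circle}(1) that $\theta(X_\infty)=\Theta(\Xi)$ almost surely, where $\Theta:\partial D\to\bR/\bZ$ is a suitably normalized distribution function of $\omega$. This is a homeomorphism, since $\omega$ has full support and no atoms.

Suppose that vertices $y_n$ converge to $\alpha\in\partial G$ and also to $\xi\in\partial D$. From two paths of the walk, we can form a line whose ends converge in the closed disk to points $\zeta$ and $\zeta'$ on either side of $\xi$, as close to $\xi$ as we like, and converge in the Martin compactification to minimal points at which $\theta$ equals $\Theta(\zeta)$ and $\Theta(\zeta')$. For large $n$, $y_n$ lies on the side of this line adjacent to $\xi$. By Lemma \ref{Lem:Circle}(3), $\theta(\alpha)$ lies in the image under $\Theta$ of the short closed arc between $\zeta$ and $\zeta'$. Hence $\theta(\alpha)=\Theta(\xi)$. By compactness, every sequence of vertices converging to $\alpha$ converges to $\Theta^{-1}(\theta(\alpha))$ in the closed disk, and the theorem follows.
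\end{proof}

\section{Identification of the Martin boundary with the circle}\label{Sect:Id}

We now show that a unimodular map has no exceptional points.

\subsection{Level curves}
For the moment, $G$ is still a fixed transient plane map whose harmonic measure has no atoms. For each exceptional point $\xi$, let
\[
\phi_\xi=\log\frac{K_{\alpha^+(\xi)}}{K_{\alpha^-(\xi)}} .
\]
By Theorem \ref{THM:Martin}(3), $\phi_\xi$ tends to $+\infty$ along the $\alpha^+(\xi)$-process and to $-\infty$ along the $\alpha^-(\xi)$-process.

A \emph{level} is a function $\psi=\pm\phi_\xi-t$, where $\xi$ is exceptional and $t\in\bR$ is such that $\psi$ has no zeros. (This excludes only countably many $t$.) We give the set of levels the measure $\lambda$ obtained by summing Lebesgue measure in $t$ over both signs and all exceptional $\xi$. Changing $o$ adds a constant to $\phi_\xi$, and reversing the orientation of the plane changes its sign. Thus the set of levels and the measure $\lambda$ depend only on $G$. Let $L(\psi)$ be the set of edges across which $\psi$ changes sign. By \eqref{Eqn:Osc}, for any edge $e$ with endpoints $x$ and $x'$,
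\begin{equation}\label{Eqn:Intensity}
\lambda\left\{\psi: e\in L(\psi)\right\}=2\sum_\xi\left|\phi_\xi(x)-\phi_\xi(x')\right|\leq 6\log\left(\deg x\,\deg x'\right).
\end{equation}

\begin{Lemma}\label{Lem:Curve}
For every level $\psi$, the sets $\{\psi>0\}$ and $\{\psi<0\}$ are connected. There is a simple proper curve $\ell:\bR\to\bR^2$ which crosses each edge of $L(\psi)$ once and otherwise avoids $G$. It gives $L(\psi)$ the order type of $\bZ$, and this order is determined by $G$ and $\psi$ up to reversal.
\end{Lemma}

\begin{proof}
Write $\psi=\log(h/h')$, where $h$ and $h'$ are non-proportional minimal harmonic functions. Under the $h$-process, $e^{-\psi(X_n)}$ is a positive martingale. So if $\psi(x)>0$, then with probability at least $1-e^{-\psi(x)}$, the $h$-process from $x$ never leaves the component of $\{\psi>0\}$ containing $x$. Since $h$ is minimal, the $h$-process from any vertex almost surely remains in this component from some time on. Hence there is only one component, and it is infinite. The same is true of $\{\psi<0\}$.

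Going around the boundary of a face, each maximal stretch of vertices with $\psi>0$, unless it is the entire boundary, lies between two edges of $L(\psi)$. Join the midpoints of these two edges by an arc in the face, keeping all such arcs disjoint. The arcs fit together into disjoint simple curves, each of which is closed or proper, since the faces are finite. Each curve separates the plane, crosses some edge of $L(\psi)$ exactly once, and avoids the connected subgraphs spanned by $\{\psi>0\}$ and $\{\psi<0\}$. These subgraphs therefore lie on opposite sides of it, so it crosses every edge of $L(\psi)$. Thus there is only one curve. It is not closed, because both subgraphs are infinite.
\end{proof}

We now define some subsets of $L(\psi)$. For positive integers $m$, $k$, and $N$, let $S_{m,k,N}(\psi)$ be the set of edges in $L(\psi)$ whose endpoint $x$ with $\psi(x)<0$ has the following property:
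\begin{quote}
with positive probability, $k$ independent walks started from $x$ all remain in $\{-m<\psi<0\}$ forever, and their trajectories from time $N$ on are pairwise disjoint.
\end{quote}
This definition refers only to $G$ and $\psi$. We call a first or last element of a subset of $L(\psi)$ an \emph{extreme} element.

\begin{Lemma}\label{Lem:Cusp}
Let $\psi$ be a level, and suppose that for some $m_0$, the walk from $o$ remains in $\{-m_0<\psi<0\}$ forever with positive probability. Then one of the sets $S_{m,k,N}(\psi)$ has an extreme element.
\end{Lemma}

\begin{proof}
Fix an edge $e\in L(\psi)$, and let $x$ be its endpoint with $\psi(x)<0$. By Lemma \ref{Lem:Curve}, we can join $x$ to $o$ by a path in $\{\psi<0\}$. Choose an integer $m\geq m_0$ such that this path lies in $\Sigma=\{-m<\psi<0\}$. Then the walk from $x$ remains in $\Sigma$ forever with positive probability. Since $\nu$ has no atoms, independent walks almost surely have different limits, and so are eventually disjoint. Hence for every $k$ there is an $N$ with $e\in S_{m,k,N}(\psi)$.

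Let $\xi$ be the exceptional point from which $\psi$ arises. Using paths of the $\alpha^\pm(\xi)$-processes, we can form a line $\Gamma$ between $\alpha^+(\xi)$ and $\alpha^-(\xi)$ such that $\psi\to+\infty$ along one end and $\psi\to-\infty$ along the other. The set $P$ of vertices of $\Gamma$ lying in $\Sigma$ is finite. By Lemma \ref{Lem:Circle}(1), one of the two intervals between $\alpha^+(\xi)$ and $\alpha^-(\xi)$ has harmonic measure zero. Let $U$ be the side of $\Gamma$ facing it. Almost every path of the walk is eventually on the other side, so the walk from any vertex of $U\cup\Gamma$ almost surely visits $\Gamma$.

The function $\psi$ changes sign along $\Gamma$ a finite and odd number of times. So $\ell$ crosses $\Gamma$ a finite and odd number of times, and one end of $\ell$ is eventually in $U$. Let $e_1,e_2,\ldots$ be the edges crossed by this end, and let $x_j$ be the endpoint of $e_j$ with $\psi(x_j)<0$. For large $j$, $x_j$ lies in $U\cup\Gamma$, so a walk from $x_j$ that remains in $\Sigma$ almost surely visits $P$.

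Now take $k=|P|+1$, and choose $N$ with $e\in S_{m,k,N}(\psi)$. For large $j$, the graph distance from $x_j$ to $P$ exceeds $N$. If $k$ walks from $x_j$ remain in $\Sigma$, then each of them visits $P$ after time $N$, and two of them must visit the same vertex of $P$. So $e_j\notin S_{m,k,N}(\psi)$ for all large $j$. Thus $S_{m,k,N}(\psi)$ is non-empty and is bounded in one direction.
\end{proof}

\subsection{Two mass transports}
Now let $(G,o)$ be as in Theorem \ref{THM:Main}. The Liouville property does not depend on the root, so conditioning on its failure preserves unimodularity, and we do so. By Lemma \ref{Lem:Atoms}, everything above applies almost surely. The mass transport principle gives
\begin{equation}\label{Eqn:Moment}
\E\sum_{e=ox'}\log\left(\deg o\,\deg x'\right)=2\,\E\left[\deg o\,\log\deg o\right]<\infty,
\end{equation}
where the sum is over the oriented edges leaving $o$.

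The transports below are measurable, for the following reason. Take $\beta_0$ in the definition of $\theta$ to be the limit of an auxiliary walk. Since the cyclic order of limits can be read from the paths, $\theta(X_\infty)$ is a Borel function of the map and the two paths. By Lemma \ref{Lem:Ends},
\[
K_{\alpha^+(\xi)}(x)=\lim_{\eps\downarrow0}\frac1\eps\,\Prob_x\left(\theta(X_\infty)\in(\xi,\xi+\eps)\right),
\]
and similarly for $\alpha^-(\xi)$, so these kernels are jointly Borel in the map, the auxiliary path, and $\xi$. The exceptional points therefore form a Borel set with countable sections, and they can be enumerated in a Borel way by the Lusin-Novikov theorem \cite[Theorem 18.10]{Kechris}. The auxiliary walk affects only the labeling of the exceptional points, and not the set of functions $\pm\phi_\xi$.

The first transport takes place along the path of the walk.

\begin{Lemma}\label{Lem:First}
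Almost surely, for every exceptional point $\xi$, the function $\phi_\xi$ is bounded along almost every path of the walk from $o$.
\end{Lemma}

\begin{proof}
We work under the stationary law $\Q$. Since $\nu$ has no atoms and there are countably many exceptional points, Theorem \ref{THM:Martin}(3) shows that, almost surely, for all exceptional $\xi$,
\[
K_{\alpha^+(\xi)}(X_n)\,K_{\alpha^-(\xi)}(X_n)\longrightarrow0\quad\text{as $|n|\to\infty$.}
\]
Let $\tau_\xi\in\bZ$ be the first time at which this positive sequence attains its maximum. A change of root multiplies the sequence by a constant, so $\tau_\xi$ is equivariant under the shift.

For every exceptional $\xi$, let each time $n$ send mass $|\phi_\xi(X_{n+1})-\phi_\xi(X_n)|$ to the time $\tau_\xi$. By \eqref{Eqn:Intensity} and \eqref{Eqn:Moment}, the total mass sent by time zero has finite expectation. By stationarity, so does the total mass received by time zero, and hence every time receives finite mass almost surely. The mass received by $\tau_\xi$ is at least $\sum_{n\in\bZ}|\phi_\xi(X_{n+1})-\phi_\xi(X_n)|$, so this sum is finite.
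\end{proof}

The second transport takes place along the level curves.

\begin{Lemma}\label{Lem:Second}
Almost surely, for $\lambda$-almost every level $\psi$, none of the sets $S_{m,k,N}(\psi)$ has an extreme element.
\end{Lemma}

\begin{proof}
Fix $m$, $k$, and $N$. Let $Z(\psi)$ be the set of endpoints of the extreme elements of $S_{m,k,N}(\psi)$, so that $|Z(\psi)|\leq4$. Define
\[
T(G,x,y)=\int\#\left\{e\in L(\psi):\text{$x$ is an endpoint of $e$}\right\}\,\mathbf{1}_{\{y\in Z(\psi)\}}\,\lambda(d\psi).
\]
By \eqref{Eqn:Intensity} and \eqref{Eqn:Moment}, $\E\sum_yT(G,o,y)<\infty$. On the other hand, every $L(\psi)$ is infinite, so $\sum_xT(G,x,o)=\infty$ whenever $\lambda\{\psi:o\in Z(\psi)\}>0$. By the mass transport principle, $\lambda\{\psi:o\in Z(\psi)\}=0$ almost surely. By unimodularity, the same is then true with every vertex in place of $o$, so $Z(\psi)$ is empty for $\lambda$-almost every $\psi$. There are countably many triples $(m,k,N)$, and the lemma follows.
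\end{proof}

\subsection{The identification}
The last three lemmas leave no room for an exceptional point.

\begin{proof}[Proof of Theorem \ref{THM:Main}]
Take $G$ for which the conclusions of Lemmas \ref{Lem:First} and \ref{Lem:Second} hold, and suppose that $\xi$ is exceptional. By Lemma \ref{Lem:First}, there is a $t_0$ such that the walk from $o$ remains in $\{|\phi_\xi|<t_0\}$ forever with positive probability. Then every level $\psi=\phi_\xi-t$ with $t>t_0$ satisfies the hypothesis of Lemma \ref{Lem:Cusp}, with $m_0=t+t_0$. These levels have infinite $\lambda$-measure, which contradicts Lemma \ref{Lem:Second}.

So $\theta$ is a continuous bijection from the compact space $\partial G$ to the circle, and hence a homeomorphism. Every fiber contains a minimal point, so every point is minimal. For a faithful drawing, the map in Theorem \ref{THM:Det} is now a continuous bijection of compact spaces, and is thus also a homeomorphism.
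\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:CP}]
As recalled in the introduction, it is proven in \cite{AHNR} that almost surely the centers of the circles visited by the walk converge to a point $\Xi\in\partial D$, the law of which has full support and no atoms. The radii of the circles tend to zero because their total area is finite. So joining the centers of tangent circles by segments gives a faithful drawing. In particular, $G$ is not Liouville, and the first statement follows from Theorem \ref{THM:Main}.

Now fix $\xi\in\partial D$. By Theorem \ref{THM:Martin}(3), $K_\xi$ tends to zero along almost every path of the walk. Let $J$ be a closed arc not containing $\xi$, and choose a non-degenerate closed arc $I_i$, for $i=1,2$, in each component of $\partial D\setminus(J\cup\{\xi\})$. There are $\delta>0$ and neighborhoods $U$ of $J$ and $U'$ of $\xi$, each with connected intersection with $D$, such that for each $i$, with probability at least $\delta$, the walk from $o$ converges to a point of $I_i$ and its edges avoid $U\cup U'$. For a vertex $y\in U'$, the supermartingale $K(X_n,y)$ starts at one, so it ever exceeds $2/\delta$ with probability at most $\delta/2$. Hence there is a line separating $U$ from $U'$ on which $K(\cdot,y)\leq2/\delta$. Stopping the walk on this line shows that the same bound holds in $U$. Letting $y\to\xi$, we see that $K_\xi$ is bounded near $J$, and thus outside every neighborhood of $\xi$.

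Conversely, let $h$ have the two stated properties. By Theorem \ref{THM:Martin}(3), $\nu_h$ is singular with respect to $\nu$, and so $1/h$ tends to zero along the $h$-process. Since $h$ is bounded away from $\xi$, this process converges to $\xi$. Therefore $\nu_h$ is concentrated at $\xi$.
\end{proof}

\section{Triangulations with an upper curvature bound}\label{Sect:Seven}

Let $G$ be a simple plane triangulation with all degrees at least seven, with graph distance $d$, and let $M$ be the associated $\mathrm{CAT}(-1)$ surface. Then $G$ is quasi-isometric to $M$, and hence is Gromov hyperbolic with boundary $\SI(M)$ \cite{BH}. Moreover, $M\cup\SI(M)$ is a closed disk \cite{DJ}, so we have a drawing of $G$ in $D$, in which the diameters of the edges tend to zero. We also use the standard description of spheres in such a triangulation (see \cite[Section 7]{JS}). Namely, if $x\neq w$, then at most two neighbors of $x$ are closer to $w$ than $x$ is, and at most two are at the same distance.

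\begin{proof}[Proof of Theorem \ref{THM:Seven}]
For any vertex $w$, the process $d(w,X_n)$ has increments bounded by one and drift at least $1/7$. So for small $\eps>0$, the expectation of $e^{-\eps d(w,X_n)}$ decreases by a fixed factor at each step, and
\begin{equation}\label{Eqn:Drift}
\E_x\sum_{n\geq0}e^{-\eps d(w,X_n)}\leq Ce^{-\eps d(w,x)}\quad\text{for all $x$ and $w$.}
\end{equation}
Write $(\cdot|\cdot)_w$ for the Gromov product. For small $\eps$, hyperbolicity gives
\[
e^{-\eps(x_0|x_n)_w}\leq C\sum_{i=0}^ne^{-\eps d(w,x_i)}
\]
for every path $x_0,\ldots,x_n$ (see \cite[Chapter III.H.3]{BH}). Hence the walk converges almost surely to a point $\Xi\in\SI(M)$, and
\[
\E_x\left[e^{-\eps(x|\Xi)_w}\right]\leq Ce^{-\eps d(w,x)} .
\]
Taking $w=o$, we see that the law of $\Xi$ under $\Prob_x$ converges to the point mass at $\xi$ as $x\to\xi\in\SI(M)$. So the Dirichlet problem at infinity is solvable, and the law of $\Xi$ has full support. If instead $w$ lies on a geodesic ray from $x$ to $\xi$, then $(x|\xi)_w$ is bounded, so $\Prob_x(\Xi=\xi)\leq Ce^{-\eps d(w,x)}$. Letting $w\to\xi$ shows that there are no atoms. Thus the drawing is faithful, and the first statement follows from Theorem \ref{THM:Det}.

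For the example, start with the infinite strip made of the triangles $u_ju_{j+1}u_{j+2}$, for $j\in\bZ$. Its two boundary lines consist of the even and the odd $u_j$, and each $u_j$ has four neighbors in the strip. We fill in the two complementary half-planes one layer at a time. To add a layer, put a triangle on each boundary edge, and then put a fan of triangles at each boundary vertex so as to give it a prescribed degree. The new boundary vertices have degree three or four, so any degrees of at least seven can be prescribed at every stage. We give $u_j$ degree $d_{|j|}$, where
\[
d_0=7\quad\text{and}\quad d_n=2^n\,d_0\cdots d_{n-1},
\]
and we give all other vertices degree seven. Let $o=u_0$. Deleting the edges $u_ju_{j+1}$ splits the graph into an even half and an odd half.

For a function $f$, write $Af(j)=f(u_{j-1})+f(u_{j+1})$. Let $f$ be positive and superharmonic with $f(o)=1$. If $n\geq1$ and $|i|\leq n+1$, then $u_i$ can be reached from $u_0$ by a simple path whose earlier vertices have indices of absolute value at most $n-1$, all with the same sign. So \eqref{Eqn:Harnack} gives $f(u_i)\leq d_0\cdots d_{n-1}$, and therefore $Af(j)\leq2^{1-|j|}d_{|j|}$ for all $j$. Also, \eqref{Eqn:Drift} with $w=x=u_j$ gives $g(\cdot,u_j)\leq g(u_j,u_j)\leq C/d_{|j|}$. Hence, uniformly in $x$ and $f$,
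\begin{equation}\label{Eqn:Rungs}
g(x,u_j)\,Af(j)\leq C\,2^{-|j|} .
\end{equation}
Let $g_0\leq g$ be the Green's function of the walk killed when it first changes halves. If $x$ and $y$ lie in different halves and $f=K(\cdot,y)$, then decomposing at the first change gives
\begin{equation}\label{Eqn:Crossing}
f(x)=\sum_{j\in\bZ}g_0(x,u_j)\,Af(j).
\end{equation}

Choose even integers $j_n\to\infty$ such that $u_{j_n}$ converges to a point $\xi\in\SI(M)$, and such that $K(\cdot,u_{j_n})$ and $K(\cdot,u_{j_n+1})$ converge to harmonic functions $h$ and $h'$. Since $u_{j_n}$ and $u_{j_n+1}$ are adjacent, both Martin points lie over $\xi$. By \eqref{Eqn:Rungs} and dominated convergence, $h$ satisfies \eqref{Eqn:Crossing} on the odd half, and $h'$ satisfies it on the even half. If $h=h'$, then $h\leq\sum_jAh(j)\,g(\cdot,u_j)$ on all of $V$, and the right-hand side is a potential by \eqref{Eqn:Rungs}. No positive harmonic function is dominated by a potential, so $h\neq h'$.
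\end{proof}

This example shows that unimodularity cannot be removed from Theorem \ref{THM:Main}. The assumption that faces are bounded cannot be removed either, since the Martin boundary of a regular tree is a Cantor set. There, the level curves of Lemma \ref{Lem:Curve} run off into unbounded faces after finitely many steps, and the second mass transport gives no contradiction. We do not know whether the moment condition can be weakened to $\E[\deg o]<\infty$. Nor have we looked for the slowest growth of degrees at which an exceptional point can appear. An answer would be the discrete counterpart of the matched curvature bounds in \cite{Neel19}.

\end{document}
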